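\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\HZ}{\mathrm H\mathbb Z}
\newcommand{\HF}{\mathrm H\mathbb F}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\vcd}{\mathrm{vcd}}
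\newcommand{\Real}{\mathrm{Re}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}

\title{Topological models for the motivic stable stems of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the motivic stable homotopy groups of spheres over $\Z$, in all bidegrees and at all primes, in terms of topological data and Galois cohomology. They are finitely generated, and in weight zero they are sums of classical stable homotopy groups. We construct models for every cellular motivic spectrum over every number ring, with no regularity hypothesis and no prime inverted. The proofs rest on a convergence theorem for Voevodsky's slice filtration over general noetherian base schemes.
\end{abstract}

\maketitle
\tableofcontents

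\section{Introduction}

Every scheme maps to $\Spec(\Z)$, so the groups $\pi_{s,w}(\one_\Z)$ act on all invariants represented in stable motivic homotopy theory. Over $\CC$ and $\RR$ the corresponding groups belong, after completion, to classical and $C_2$-equivariant topology \cite{Lev14,GIKR,Pst,BHS}. Most other fields are treated in \cite{BBX}. For arithmetic bases, Bachmann and {\O}stv{\ae}r \cite{BO} proved that a cellular motivic spectrum $E$ over $\Z[1/2]$ gives a cartesian square
\[
\begin{CD}
E(\Z[1/2])^\wedge_2 @>>> E(\RR)^\wedge_2\\
@VVV @VVV\\
E(\F_3)^\wedge_2 @>>> E(\CC)^\wedge_2.
\end{CD}
\]
They found similar squares for other number rings and other primes. Their method, which goes back to Dwyer and Friedlander \cite{DF}, needs the prime to be regular and to be invertible on the base. In particular it does not apply to $\Z$ at any prime. Over $\Z$, R\"ondigs \cite{Ron} has recently shown that $\pi_{s,w}(\one_\Z)=0$ for $s<w$, and has identified the groups with $s=w$ with Milnor--Witt $K$-theory.

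We remove both restrictions and describe all the stems. At the prime $2$, the finite field disappears from the model.

\begin{theorem}\label{thm:two}
Let $\psi$ be an automorphism of the field $\CC$ with $\psi(\sqrt2)=-\sqrt2$. For $E\in\SH(\Z)^\cell$ there is a natural fiber sequence
\[
E(\Z)^\wedge_2\longrightarrow E(\RR)^\wedge_2\xrightarrow{\ \theta\ }(\Sigma^{0,-2}E)(\CC)^\wedge_2,
\]
in which $\tau^2\theta$ is restriction to $\CC$ followed by $\psi-1$. Here $\tau\in\pi_{0,-1}((\one_\CC)^\wedge_2)$ lifts the generator of $H^{0,1}(\CC;\F_2)$.
\end{theorem}

\begin{example}
For $E=\mathrm{KGL}$ we recover the $2$-adic fiber sequence $K(\Z)\to ko\to bsu$ which defines B\"okstedt's model for $K(\Z)$ \cite{Bok,RW}. The theorem applies equally to algebraic cobordism and to the spheres.
\end{example}

Write $\Gamma_w(X)=\map(S^{0,w},\one_X)$, so that $\pi_s\Gamma_w(X)=\pi_{s,w}(\one_X)$. Let
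\[
\Sph_w=\mathrm{Tot}\,\big(\tau_{\ge 2w}\MU^{\wedge\bullet+1}\big)
\]
be the filtration of the classical sphere spectrum underlying the Adams--Novikov spectral sequence. It is the whole sphere for $w\le0$, and $\Gamma_w(\CC)^\wedge_\ell\simeq(\Sph_w)^\wedge_\ell$ by \cite{GIKR,Pst}. We write $M(A)$ for the Moore spectrum of an abelian group $A$.

\begin{theorem}\label{thm:stems}
All the groups $\pi_{s,w}(\one_\Z)$ are finitely generated. The completions of $\Gamma_w(\Z)$ are as follows.
\begin{enumerate}
\item $\Gamma_w(\Z)^\wedge_2$ is the fiber of $\theta\colon\Gamma_w(\RR)^\wedge_2\to(\Sph_{w+2})^\wedge_2$.
\item Let $\ell$ be an odd prime with $\ell-1\mid w$, and let $q$ be an odd prime generating $(\Z/\ell^2)^\times$. Then
\[
\Gamma_w(\Z)^\wedge_\ell\simeq (S^w)^\wedge_\ell\oplus\Gamma_w(\F_q)^\wedge_\ell .
\]
The second summand is the fiber of a map $(\Sph_w)^\wedge_\ell\to(\Sph_{w+\ell-1})^\wedge_\ell$.
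\item Let $\ell$ be an odd prime with $\ell-1\nmid w$, and put $H^i=H^i_\et(\Z[1/\ell],\Z_\ell(-w))$. Then
\[
\Gamma_w(\Z)^\wedge_\ell\simeq\Big(S^w\ \oplus\ \Sigma^{-1}M(H^1)\wedge\Sph_{w+2}\ \oplus\ \Sigma^{-2}M(H^2)\wedge\Sph_{w+2}\Big)^\wedge_\ell .
\]
\end{enumerate}
\end{theorem}

Irregular primes enter through $H^2$. For instance, $\Gamma_{-12}(\Z)$ is $691$-adically the sum of $S^{-12}$ and $\Sigma^{-2}M(\Z/691)$. In weight zero the answer is entirely classical. It is the counterpart over $\Z$ of the theorems of Levine over $\CC$ \cite{Lev14} and of Heller and Ormsby over $\RR$ \cite{HO}.

\begin{corollary}\label{cor:zero}
Let $\pi_s$ denote the classical stable stems. For every $s\ge1$ there is an isomorphism
\[
\pi_{s,0}(\one_\Z)\cong\pi_s\oplus\pi_s\oplus\pi_{s+1}\oplus\pi_s(\Sigma^\infty\RR\mathrm P^\infty).
\]
\end{corollary}

For $s=1,2,3$ these groups are $(\Z/2)^4$, $(\Z/2)^3\oplus\Z/24$ and $(\Z/24)^2\oplus\Z/8$. The pattern $\pi_s\oplus\pi_{s+1}$ was observed over finite fields by Wilson and {\O}stv{\ae}r \cite{WO}.

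\begin{remark}
Finite generation holds over every number ring $R$; see Theorem \ref{thm:fg}. For every prime $\ell$ and every cellular $E$, Theorem \ref{thm:model} gives a three-term resolution of the completion of $E(R)$ by real and complex invariants. Proposition \ref{prop:etale} is a spherical Quillen--Lichtenbaum theorem for $R$. For $K(1)$-local $K$-theory, irregular number rings were treated by Dwyer and Mitchell \cite{DM}.
\end{remark}

To pass from motivic cohomology to the sphere we need the slice filtration to converge. Voevodsky conjectured convergence for finite spectra over perfect fields \cite[Conjecture 13]{Voe}. Kriz observed that this fails over $\RR$. Levine proved it, away from the characteristic, for fields of finite cohomological dimension, and proposed a corrected form involving completion at the fundamental ideal \cite{Lev13}. Further results over fields are in \cite{RSO}, \cite{BEO} and \cite[Appendix D]{BEnM}. Bachmann and {\O}stv{\ae}r treat cellular spectra over $2$-regular number rings, and expect such results to hold over more general bases \cite[\S5]{BO}. We prove the following. Put $\delta=1-\langle-1\rangle\in\pi_{0,0}(\one)$.

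\begin{theorem}\label{thm:conv}
Let $S$ be a noetherian scheme of finite dimension and let $E\in\SH(S)$ be compact.
\begin{enumerate}
\item The slice filtration on $\pi_{s,w}E$ and the filtration by the subgroups $\eta^n\pi_{s-n,w-n}E$ define the same topology. The slice completion of $E$ is $E^\wedge_\eta$.
\item Suppose that $1/2\in S$ and that the virtual $2$-cohomological dimensions of the residue fields of $S$ are bounded. Alternatively, suppose that $S$ is the spectrum of a number ring and that $E$ is cellular. Then the towers $\{\pi_{s,w}(f_nE/\delta)\}_n$ are pro-zero, and the slice filtration on each $\pi_{s,w}f_mE$ defines the $\delta$-adic topology. This filtration is finite if no residue field of $S$ is formally real.
\end{enumerate}
\end{theorem}

The scheme $S$ may be singular, and no prime is inverted in the coefficients. Over a field of characteristic $\ne2$, part (2) gives Levine's form of the conjecture with no hypothesis at odd primes. We do not prove (2) for arbitrary schemes with points of characteristic $2$.

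Our arguments use two recent preprints in an essential way. Bachmann and Hopkins \cite{BH26} prove the Hopkins--Morel isomorphism at the characteristic, and Bachmann, Elmanto and Morrow \cite{BEM} determine the zeroth slice of the sphere over all schemes. These results control the $\eta$-completion of the sphere. The passage to the sphere itself, notably at the primes above $2$, is the subject of \S\ref{sec:conv}.

\subsection*{Organization}
Section \ref{sec:eta} compares the slice tower with the $\eta$-adic tower. Section \ref{sec:conv} proves Theorem \ref{thm:conv}(2), by showing that a certain slice completion commutes with base change. Section \ref{sec:models} builds the models by obstruction theory and proves Theorem \ref{thm:two}. Section \ref{sec:app} applies them to the spheres.

\subsection*{Notation and conventions}
A \emph{number ring} is obtained from the ring of integers of a number field by inverting finitely many primes, possibly none. For $E\in\SH(S)$ and a quasi-compact quasi-separated $S$-scheme $X$ we put
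\[
E(X)=\map(\one_X,E_X),\qquad \Gamma_w(X,E)=(\Sigma^{0,-w}E)(X),\qquad \F_\ell(j)(X)=\Gamma_{-j}(X,\HF_\ell).
\]
These are cdh sheaves in $X$ \cite{Cis}, and they commute with filtered colimits of rings. The spectrum $\HZ$ is that of \cite{Spi18}. The effective covers and the slices are $f_n$ and $s_n$, and $\SH(S)^\cell$ is the localizing subcategory generated by the spheres. Connectivity of motivic spectra refers to the homotopy $t$-structure. For a field $k$ we put $\vcd_2(k)=\mathrm{cd}_2(k(\sqrt{-1}))$.

With $\rho=[-1]$ we have $\delta=-\eta\rho$ and $\delta^2=2\delta$. After inverting $2$, the idempotent $\delta/2$ splits $\SH(S)$ into a \emph{plus part}, on which $\eta=0$, and a \emph{minus part}, on which $\rho$ is invertible. By \cite{Bac18}, $\SH(S)[\rho^{-1}]$ is the category of sheaves of spectra on the real spectrum of $S$.

\section{Slices and the Hopf map}\label{sec:eta}

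\subsection{Overview}
In this section $S$ is noetherian of finite dimension. We use three results from the literature.
\begin{enumerate}
\item[(A)] Over $\Z$ we have $\MGL/(t_1,t_2,\dots)\simeq\HZ$, where the $t_i$ generate the Lazard ring $L$ \cite{BH26}. In particular $\HZ$ is cellular.
\item[(B)] Over every quasi-compact quasi-separated scheme $X$ we have $\HZ\simeq s_0\one$ \cite[Corollary 9.7]{BEM}. In particular $\Gamma_w(X,\HZ)=0$ for $w>0$.
\item[(C)] If $E\in\SH(S)_{\ge r}$, then $\pi_{s,w}E=0$ for $s-w<r-\dim S$ \cite{Dru}.
\end{enumerate}

Call a tower $\{T_n\}$ in $\SH(S)$ \emph{negligible} if for all $n$ and $r$ the map $T_N\to\tau_{<r}T_n$ is null for $N\gg0$. It is equivalent to require $\colim_n[T_n,Y]=0$ for every $Y$ that is bounded above. Negligible towers are therefore closed under shifts, cofibers and retracts. They are also closed under smashing with an object that is bounded below. By (C), the homotopy groups of a negligible tower over any smooth $S$-scheme are pro-zero. In particular its limit is zero.

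\begin{theorem}\label{thm:eta}
Let $E\in\SH(S)$ be compact. The tower $\{f_nE/\eta\}$ is negligible, and so are the cofibers of the two maps of towers
\[
\{\Sigma^{n,n}E\}\longleftarrow\{\Sigma^{n,n}f_nE\}\xrightarrow{\ \eta^n\ }\{f_nE\}.
\]
Here the transition maps on the factors $S^{n,n}$ are given by $\eta$.
\end{theorem}

All three towers map compatibly to $E$, so this implies Theorem \ref{thm:conv}(1). For cellular spectra of finite type over a field, away from the characteristic, the resulting comparison of completions is due to R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite[\S3]{RSO}.

\subsection{Proofs}
Let $I=\fib(\one\to\MGL)$, write $I^m$ for its smash powers, and put $\one/I^m=\cof(I^m\to\one)$. The Schubert cells of $\MGL$ are spheres $S^{2k,k}$, and the first two form $\one/\eta$. Thus $I$ has cells $S^{2k-1,k}$ with $k\ge1$, and $\eta$ lifts to a map $S^{1,1}\to I$ with $1$-connective cofiber.

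\begin{lemma}\label{lem:slices}
\begin{enumerate}
\item The spectrum $f_n(\one/I^m)$ is $(n-m)$-connective.
\item The spectrum $f_n\one$ is built by colimits and extensions from spheres $S^{p,q}$ with $p\ge q\ge n$. It commutes with base change.
\item The slice $s_q\one$ is a finite extension of spectra $\Sigma^{p,q}\HZ$ with $p\ge q$.
\item We have $s_1\one\simeq\Sigma^{1,1}\HF_2$, and $s_q\one/\ell=0$ unless $\ell-1\mid q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A), (B) and \cite[\S4]{Spi10}, the cover $f_n\MGL$ is a colimit of spectra $\Sigma^{2q,q}\MGL$ with $q\ge n$, and $s_q\MGL\simeq\Sigma^{2q,q}\HZ\otimes L_q$. Now $\one/I^m$ is a finite extension of the spectra $\MGL\wedge I^j$ with $j<m$. Each of these is a sum of spectra $\Sigma^{2k-j,k}\MGL$ with $k\ge j$, finitely many for each $k$. This gives (1).

The spectrum $I^m$ has cells $S^{2k-m,k}$ with $k\ge m$. For $m\ge n$ we thus have a cofiber sequence $I^m\to f_n\one\to f_n(\one/I^m)$. This gives (3) and the first claim of (2). The base change property follows from these and (B).

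Over both $\Z$ and $\CC$ we have $\map(\HZ,\HZ)=\map(\one,\HZ)=\Z$. Hence base change from $\Z$ to $\CC$ is fully faithful on the thick subcategory generated by $\Sigma^{0,q}\HZ$. So (4) can be checked over $\CC$, where the slices are given by the Adams--Novikov $E_2$-term \cite[\S8]{Lev14}.
\end{proof}

Call a smooth $S$-scheme $X$ \emph{basic} if it is affine and its relative tangent bundle is trivial, of rank $d$ say. Basic schemes generate the very effective spectra under colimits and extensions. Choose a compactification $\bar X$ over $S$ in which $X$ is dense, with boundary $\partial X$. Smooth purity, localization and proper base change give
\begin{equation}\label{eq:compact}
(T\wedge X_+)(U)\simeq\fib\big((\Sigma^{2d,d}T)(\bar X_U)\to(\Sigma^{2d,d}T)(\partial X_U)\big)
\end{equation}
for all $T\in\SH(S)$ and all smooth $S$-schemes $U$.

\begin{proof}[Proof of Theorem \ref{thm:eta}]
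\emph{Step 1: the tower $\{I^m/\eta\}$ is negligible.} The element $\eta^2$ acts by zero on $\one/\eta$. Hence $I^2/\eta\to\one/\eta$ factors through $N\wedge\one/\eta$, where $N=\cof(S^{2,2}\to I^2)$ is $1$-connective. By iteration, $I^{m+2r}/\eta\to I^m/\eta$ factors through the $r$-connective object $N^{\wedge r}\wedge I^m/\eta$.

\emph{Step 2: the tower $\{f_n\one/\eta\}$ is negligible.} Fix $n\ge0$ and $r$, and put $Y=\tau_{<r}(f_n\one/\eta)$. By Step 1 there is an $m\ge n$ such that the composite $I^m/\eta\to I^n/\eta\to Y$ is null. For $n'\ge n$, the map $f_{n'}\one/\eta\to Y$ then vanishes on $f_{n'}(I^m)/\eta$. So it factors through $f_{n'}(\one/I^m)/\eta$. By Lemma \ref{lem:slices}(1) it is null once $n'\ge m+r$.

\emph{Step 3: the tower $\{f_nE/\eta\}$ is negligible.} The objects with this property form a thick subcategory which is stable under Tate twists. So we may take $E=X_+$ with $X$ basic. By \eqref{eq:compact} and (B) we have $f_{d+1}(\HZ\wedge X_+)=0$. Lemma \ref{lem:slices}(3) then gives $f_{n+d}((\one/f_n\one)\wedge X_+)=0$. Hence
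\[
\cof(f_n\one\wedge X_+\to f_nX_+)\simeq f_n\big((\one/f_n\one)\wedge X_+\big)
\]
is $n$-effective and receives no maps from $(n+d)$-effective objects. These cofibers form a pro-zero tower, and the claim follows from Step 2.

\emph{Conclusion of proof.} The cofiber of the right hand map is $\{f_nE/\eta^n\}$. Its transition map from level $n'$ to level $n$ factors through $f_{n'}E/\eta^n$. For fixed $n$ these objects form a negligible tower by Step 3, so the cofiber is negligible. The cofiber of the left hand map is $\{\Sigma^{n,n}E/f_nE\}$. Choose $c\ge0$ such that $E$ is $(-c)$-effective. The $n$-th term is then $(n-c)$-effective and receives no maps from $2n$-effective objects. So this tower is pro-zero.
\end{proof}

\section{Convergence over number rings and singular schemes}\label{sec:conv}

Throughout this section we put
\[
Q=\one/(2,\rho),\qquad F_n=f_n\one\wedge Q,\qquad \hat Q=\lim_n Q/F_n .
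\]
We want a lower bound for the homotopy of $\Gamma_w(X,Q)$ which is independent of $w$. For $\hat Q$ such a bound comes from motivic cohomology. We identify $Q$ with $\hat Q$ by showing that the limit defining $\hat Q$ survives base change.

\subsection{Preliminaries}

\begin{lemma}\label{lem:bounds}
\begin{enumerate}
\item If $k$ is a field of characteristic $\ne2$ with $\vcd_2(k)<\infty$, then $\Gamma_w(k,F_n)$ is $(n-\vcd_2(k))$-connective.
\item Let $B$ be the spectrum of a number ring or of one of its residue fields. For each $d$ there is a constant $c(d)$ with the following property. If $U$ is a smooth $B$-scheme of dimension $\le d$, then $\Gamma_w(U,F_q/F_{q+1})$ is $(q-c(d))$-connective for all $q$ and $w$.
\item If $P$ is a henselian local ring of such a scheme $U$, then $\Gamma_w(P,F_q/F_{q+1})$ is $w$-connective.
\item If $k$ is a residue field of a number ring, then $Q\simeq\hat Q$ in $\SH(k)$.
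\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:slices}(3), $F_q/F_{q+1}$ is a finite extension of spectra $\Sigma^{p,q}\HF_2/\rho$ with $p\ge q$.

(1) The norm residue theorem and the long exact Galois cohomology sequence of $k(\sqrt{-1})/k$ show that $\Gamma_w(k,\HF_2/\rho)$ is $(-\vcd_2(k))$-connective. Moreover $\lim_n\Gamma_w(k,F_n)=0$ by \cite{BEO}; see also \cite[Proposition 5.2]{BH20}.

(2) For a finitely generated field of characteristic $2$, motivic cohomology mod $2$ vanishes in degrees above the transcendence degree \cite{GL}. Together with the bound in (1), this bounds $\Gamma_w(-,\HF_2/\rho)$ on all residue fields of $U$ in terms of $d$. Now apply the coniveau filtration and localization for motivic cohomology \cite{Gei,Spi18}.

(3) The complex $\F_2(j)(P)$ lies in cohomological degrees $\le j$ \cite[Corollary 4.4]{Gei}.

(4) By (2), each homotopy group of the tower $\{F_n\}$ stabilizes uniformly on smooth schemes of bounded dimension. So its limit commutes with passage to generic points. In characteristic $\ne2$ the claim thus follows from (1).

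Suppose that $k$ is finite of characteristic $2$, and let $k'/k$ have transcendence degree $d$. By \cite{BH26},
\[
\pi_{**}(\one^\wedge_2)(k')\cong \mathrm{Ext}(BP_{2*}BP)\otimes_{\Z[\eta]}K^{MW}_*(k')^\wedge_2 .
\]
The first factor lies in weights $\ge0$, and $K^{MW}_n(k')^\wedge_2=0$ for $n>d$. Since homotopy sheaves are unramified, we get $\Gamma_w(U,\one/2)=0$ for $w<-\dim U$. Hence $\lim_n\Sigma^{n,n}\one/2=0$, and Theorem \ref{thm:eta} gives $\lim_nF_n=0$. See also \cite[Appendix D]{BEnM}.
\end{proof}

To compute pullbacks we use left Kan extension from smooth algebras, as in \cite[Appendix A]{EHKSY} and \cite{BEM}. Let $R$ be a number ring, $T\in\SH(R)$, and $A$ an $R$-algebra. Put
\[
\Gamma^\flat_w(A,T)=\colim_{P\to A}\Gamma_w(P,T),
\]
where $P$ runs over the smooth $R$-algebras mapping to $A$. Let $\underline{\SH}_\cdh(R)$ be the stable motivic category built from all finite type $R$-schemes with the cdh topology. By \cite{Kha}, the image of $T$ in this category represents $X\mapsto T(X)$.

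\begin{lemma}\label{lem:kan}
\begin{enumerate}
\item Let $A$ be the henselization of a finitely generated $R$-algebra at a prime. There is a simplicial resolution $P_\bullet\to A$ such that $\Gamma^\flat_w(A,T)\simeq|\Gamma_w(P_\bullet,T)|$ for all $T$. Each $P_m$ is a henselian local ring of a smooth $R$-scheme, with the same residue field as $A$.
\item Let $\phi$ be the canonical functor from $\SH(R)$ to $\SH(k)$, for a field $k$ over $R$, or to $\underline{\SH}_\cdh(R)$. A map $\phi T\to T'$ is an equivalence provided that $\Gamma^\flat_w(-,T)\to\Gamma_w(-,T')$ is an equivalence after sheafification for every $w$.
\item If $A$ is a henselian local ring of a smooth scheme over a residue field of $R$, then $\Gamma^\flat_w(A,\HF_2)\simeq\Gamma_w(A,\HF_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Resolve the finitely generated algebra by polynomial $R$-algebras in finitely many variables, and henselize each term at the preimage of the given prime. The matching maps of the resulting $P_\bullet\to A$ are surjections of henselian local rings. Points of a smooth affine scheme $X$ lift along such surjections, so $X(P_\bullet)\to X(A)$ is a trivial Kan fibration. This proves the formula for representable presheaves, and both sides preserve colimits of presheaves.

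(2) Every motivic spectrum has the standard presentation $T\simeq\colim_n\Sigma^{-n,-n}\sigma^\infty\omega^\infty\Sigma^{n,n}T$. Here $\omega^\infty$ is the underlying presheaf of spectra on affine schemes, and $\sigma^\infty$ is its left adjoint. The functor $\phi\sigma^\infty$ is left Kan extension followed by $\sigma^\infty$, and $\sigma^\infty$ inverts local equivalences. So $\phi T\to T'$ is a colimit of equivalences.

(3) This is a known property of lisse motivic cohomology \cite{BEM,Bou}, and we recall the argument. If $1/2\in A$, then $\F_2(j)(P_m)$ and $\F_2(j)(A)$ are both the truncated Galois cohomology of the common residue field \cite{Gei}. In characteristic $2$ we have $\F_2(j)(P_m)\simeq\tau^{\le j}\F_2(j)^{\mathrm{syn}}(P_m)$ by \cite{Gei,BM}. By \cite[Theorems 5.1 and 5.2]{AMMN}, syntomic cohomology commutes with the geometric realization, and its truncation $\tau^{>j}$ is constant on $P_\bullet\to A$. Hence
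\[
|\F_2(j)(P_\bullet)|\simeq\tau^{\le j}\F_2(j)^{\mathrm{syn}}(A)\simeq\Omega^j_{A,\log}[-j].
\]
This is also $\F_2(j)(A)$ by \cite{GL}. The comparison map preserves symbols, and these generate \cite{Ker}.
\end{proof}

\subsection{Number rings}

\begin{proposition}\label{prop:number}
Let $R$ be a number ring. Then $Q\simeq\hat Q$ in $\SH(R)$. Consequently $\Gamma_w(R,Q)$ is $(-c(1))$-connective for all $w$.
\end{proposition}

\begin{proof}
Let $T_n=\fib(\hat Q\to Q/F_n)=\lim_{n'}F_n/F_{n'}$. Let $P$ be a henselian local ring of a smooth $R$-scheme of dimension $\le d$. By Lemma \ref{lem:bounds}(2) and passage to a filtered colimit, $\Gamma_w(P,T_n)$ is $(n-c(d))$-connective. It is also $w$-connective. Indeed, this holds for $T_n/T_{n'}$ by Lemma \ref{lem:bounds}(3), and for $T_{n'}$ with $n'\gg0$ by the first bound.

Let $x\colon\Spec(k)\to\Spec(R)$ be the inclusion of a point. Let $A$ be a henselian local ring of a smooth $k$-scheme, and resolve it as in Lemma \ref{lem:kan}(1). By the second bound, only the finitely many $P_m$ with $m\le r-w$ contribute to $\pi_r\Gamma^\flat_w(A,T_n)$. By the first bound their contributions vanish for $n\gg0$. So the connectivity of $\Gamma^\flat_w(A,T_n)$ tends to infinity with $n$.

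Write $\hat Q_k$ for the limit of the $Q/F_n$ formed in $\SH(k)$, and consider the square
\[
\begin{CD}
\Gamma^\flat_w(A,\hat Q) @>>> \Gamma^\flat_w(A,Q/F_n)\\
@VVV @VVV\\
\Gamma_w(A,\hat Q_k) @>>> \Gamma_w(A,Q/F_n).
\end{CD}
\]
The right hand map is an equivalence by Lemma \ref{lem:kan}(3). The fiber of the top map becomes arbitrarily connective, as we just saw. So does the fiber of the bottom map, by Lemma \ref{lem:bounds}(2). Thus the left hand map is an equivalence, and Lemma \ref{lem:kan}(2) gives $x^*\hat Q\simeq\hat Q_k$.

By Lemma \ref{lem:bounds}(4), the map $Q\to\hat Q$ is now an equivalence at every point of $\Spec(R)$. It is therefore an equivalence \cite[Proposition B.3]{BHo}. The last claim follows from Lemma \ref{lem:bounds}(2).
\end{proof}

\subsection{Schemes on which $2$ is invertible}
For a noetherian $\Z[1/2]$-scheme $X$ put
\[
u(X)=\sup_{x\in X}\big(\vcd_2(k(x))+\dim\mathcal O_{X,x}\big)\ \ge\ \dim X .
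\]
Suppose that $X'\to X$ is of finite type, and that the residue field extensions at the generic points of $X'$ have transcendence degree $\le d$. The dimension inequality then gives $u(X')\le u(X)+d$.

The next lemma is the argument of \cite[\S2.4]{EHIK}, keeping track of residue fields.

\begin{lemma}\label{lem:cdh}
Suppose that $u(X)\le u<\infty$, and let $\mathcal F$ be a cdh sheaf of spectra on finite type $X$-schemes. Assume that the stalk of $\mathcal F$ is $r$-connective at every henselian valuation ring whose residue field has $\vcd_2\le u$. Then $\mathcal F(X)$ is $(r-\dim X)$-connective.
\end{lemma}

\begin{proof}
We use induction on $d=\dim X$, and may assume that $X$ is reduced. Let $X'$ run through the cofiltered system of disjoint unions of blow-ups of the irreducible components of $X$. Each $X'\to X$ is an isomorphism outside a closed subset $Z$, with preimage $Z'$, both of dimension $<d$. All these schemes satisfy $u(-)\le u$. By induction and cdh descent, the fiber of $\mathcal F(X)\to\mathcal F(X')$ is $(r-d)$-connective.

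It remains to bound $\colim\mathcal F(X')$. In the colimit of the Nisnevich descent spectral sequences only cohomological degrees $\le d$ occur. The $E_2$-term is the cohomology of the limit of the Nisnevich topoi of the $X'$. The points of this limit are henselian valuation rings whose residue fields are filtered colimits of finite extensions of residue fields of the $X'$. These fields have $\vcd_2\le u$. So the homotopy sheaves in degrees $<r$ do not contribute.
\end{proof}

\begin{proposition}\label{prop:vanish}
Let $S$ be a noetherian $\Z[1/2]$-scheme with $u(S)<\infty$. If $E\in\SH(S)$ is very effective, then $\Gamma_w(S,E\wedge Q)$ is $(-2u(S)-1)$-connective for all $w$.
\end{proposition}

\begin{proof}
We first work over $R=\Z[1/2]$. Let $V$ be a henselian valuation ring over $R$, with residue field $\kappa$. A cellular spectrum mod $2$ has the same sections on a henselian local ring of a smooth $R$-scheme as on its residue field \cite[Proposition 3.1]{BO}. By Lemma \ref{lem:kan}(1) and passage to filtered colimits we get
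\begin{equation}\label{eq:stalk}
\Gamma^\flat_w(V,F_n)\simeq\Gamma_w(\kappa,F_n).
\end{equation}
By Lemmas \ref{lem:bounds}(1) and \ref{lem:cdh}, the cdh sheafification of $\Gamma^\flat_w(-,F_n)$ has $(n-2u(X))$-connective sections on every finite type $R$-scheme $X$.

On $\Z[1/2]$-schemes, $\F_2(j)$ is the cdh sheafification of $\tau^{\le j}R\Gamma_\et(-,\F_2)$ \cite{BEM}. Hence $\F_2(j)(V)\simeq\F_2(j)(\kappa)$. Together with \eqref{eq:stalk}, this shows that the cdh sheafification of $\Gamma^\flat_w(-,Q/F_n)$ is $\Gamma_w(-,Q/F_n)$. The connectivity estimate now gives
\[
L_\cdh\Gamma^\flat_w(-,Q)\simeq\lim_n\Gamma_w(-,Q/F_n).
\]
Apply Lemma \ref{lem:kan}(2) with $T'=\lim_n\phi(Q/F_n)$ in $\underline{\SH}_\cdh(R)$. We find that $\phi Q\simeq T'$, and therefore $L_\cdh\Gamma^\flat_w(-,Q)\simeq\Gamma_w(-,Q)$. On stalks this says that $\Gamma_w(V,Q)\simeq\Gamma_w(\kappa,Q)$.

Lemmas \ref{lem:bounds}(1) and \ref{lem:cdh} now show that $\Gamma_w(X,Q)$ is $(-2u(X))$-connective for every noetherian $\Z[1/2]$-scheme $X$ with $u(X)<\infty$. If $X$ is a basic $S$-scheme of relative dimension $d$, then $\bar X$ and $\partial X$ satisfy $u(-)\le u(S)+d$. So \eqref{eq:compact} proves the proposition for $E=X_+$. The general case follows by taking colimits and extensions.
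\end{proof}

\begin{remark}
In this situation $E/2$ is $\eta$-complete. Indeed, applying the proposition to all smooth $S$-schemes shows that $\rho$ is invertible on $\lim_n\Sigma^{n,n}E/2$. So is $\eta$, while $\eta\rho=-\delta$ is nilpotent modulo $2$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:conv}(2)]
By Proposition \ref{prop:number} or \ref{prop:vanish}, we have $\pi_{s,w}(E\wedge Q)=0$ for $s\ll0$ and all $w$. Hence $\pi_{s,w}(\Sigma^{n,n}E/\rho)$ is uniquely $2$-divisible for $n\gg0$. After inverting $2$, the spectrum $E/\rho$ lies in the plus part, where $\eta=0$. So the tower $\{\pi_{s,w}(\Sigma^{n,n}E/\rho)\}$ is pro-zero.

By Theorem \ref{thm:eta}, both $\{\pi_{s,w}(f_nE/\rho)\}$ and $\{\pi_{s,w}(f_nE/\eta)\}$ are pro-zero. Since $\delta=-\eta\rho$, the same holds for $\{\pi_{s,w}(f_nE/\delta^k)\}_n$, for every $k\ge1$. It follows that the image of $\pi_{s,w}f_nE$ in $\pi_{s,w}f_mE$ lies in $\delta^k\pi_{s,w}f_mE$ for $n\gg0$. Conversely, $\eta$ acts by zero on every slice, so $\delta$ raises the slice filtration.

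If no residue field is formally real, then $\one[\rho^{-1}]=0$, and so $\delta$ is nilpotent.
\end{proof}

Over a field, every element $\langle a\rangle-1=\eta[a]$ raises the slice filtration. Hence the $\delta$-adic topology in Theorem \ref{thm:conv}(2) is also the topology defined by the fundamental ideal.

\section{Topological models for arbitrary number rings}\label{sec:models}

\subsection{Setup}
Fix a number ring $R$ with fraction field $F\subset\CC$, and a prime $\ell$. We write $(-)^\wedge$ for completion at $(\ell,\delta)$. For $\ell=2$ this is $2$-completion. For odd $\ell$ it is the plus part of the $\ell$-completion. The minus part of $E(R)[1/2]$ is the product of the minus parts at the real places of $F$, so we may leave it aside.

Put $e=[F(\zeta_\ell):F]$, and choose a transcendence basis $T$ of $\CC$ over $F$. Choose a procyclic subgroup of $\mathrm{Gal}(\CC/F(T))$ which has order prime to $\ell$ and maps onto $\mathrm{Gal}(F(\zeta_\ell)/F)$. We take the trivial subgroup if $e=1$. Let $K\subset\CC$ be its fixed field. Then
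\[
H^{**}(K;\F_\ell)=\F_\ell[t],\qquad |t|=(0,e).
\]
We say that we are in the \emph{real case} if $\ell=2$ and $F$ has $r_1>0$ real places. In the real case let $Y=\Spec(\RR^{r_1})$. Otherwise let $Y=\Spec(K)$. Put
\[
C(j)=\cof\big(\F_\ell(j)(R)\to\F_\ell(j)(Y)\big).
\]
Let $C_\et(j)$ be the corresponding cofiber for the \'etale cohomology of $R[1/\ell]$ and $Y$ with coefficients in $\mu_\ell^{\otimes j}$.

\begin{lemma}\label{lem:arith}
\begin{enumerate}
\item For $j\ge0$, the map $H^{i,j}(R;\F_\ell)\to H^i_\et(R[1/\ell],\mu_\ell^{\otimes j})$ is bijective for $i=0$ and injective for $i=1$. In particular $H^{0,*}(R;\F_\ell)=\F_\ell[t]$, and $t$ acts injectively on $H^{1,*}(R;\F_\ell)$.
\item For $j\ge2$ we have $C(j)\simeq C_\et(j)$. Outside the real case we even have $\F_\ell(j)(R)\simeq R\Gamma_\et(R[1/\ell],\mu_\ell^{\otimes j})$.
\item The complex $\bar C(j)=\cof(t\colon C(j-e)\to C(j))$ has finite cohomology, concentrated in degrees $0$ and $1$. It vanishes unless $0\le j\le e+1$.
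\end{enumerate}
\end{lemma}

\begin{proof}
The fiber of $\F_\ell(j)(R)\to\F_\ell(j)(R[1/\ell])$ is a sum of complexes $\F_\ell(j-1)(k)[-2]$, with $k$ finite of characteristic $\ell$. It vanishes for $j\ne1$ and lies in degree $2$ for $j=1$. Over $R[1/\ell]$ the motivic complex is $\tau^{\le j}R\epsilon_*\mu_\ell^{\otimes j}$, where $\epsilon$ is the map from the \'etale to the Zariski site \cite{Gei}. This gives (1).

We use the following consequences of class field theory; see \cite[II.2]{Mil} and \cite[\S4.3.1]{BO}. For $i\ge3$ the sheaf $R^i\epsilon_*\mu_\ell^{\otimes j}$ vanishes outside the real case. In the real case it is constant with value $H^i_\et(Y,\F_2)$. This gives (2). Moreover, the \'etale cohomology groups of $R[1/\ell]$ are finite, and restriction to $Y$ is surjective in degree $2$ and bijective in degrees $\ge3$.

Hence $C(j)$ has finite cohomology, in degrees $0$ and $1$, for $j\ge2$. The same holds for $j=0,1$, since $\Z(0)=\Z$ and $\Z(1)=\mathbb G_m[-1]$, and $C(j)=0$ for $j<0$. By (1), $H^0C(j)$ injects into $H^0C_\et(j)$. Since $t$ is invertible on $C_\et$, we get $H^{-1}\bar C(j)=0$. By (2), $\bar C(j)=0$ for $j\ge e+2$.
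\end{proof}

\subsection{Criterion}
We work in the completion of $\SH(R)^\cell$. For an affine $R$-scheme $g\colon X\to\Spec(R)$, let $g_*$ be the right adjoint of $g^*$ on cellular categories. It satisfies $g_*\one\wedge E\simeq g_*g^*E$ \cite[Lemma 3.2]{BO}. Let $c\colon\Spec(K)\to\Spec(R)$ be the structure map, and put $J=c_*\one$. Let $\mathcal T$ be the thick subcategory generated by the Tate twists of the objects $g_*\one$, for $X$ the spectrum of $R$, $K$, $\CC$ or a real completion of $F$.

For a cellular spectrum $Z$ put
\[
h(Z)=\bigoplus_j\Gamma_{-j}(R,\HF_\ell\wedge Z),
\]
and call $j$ the \emph{twist}. The functor of graded sections identifies cellular $\HF_\ell$-modules with graded modules over the graded $E_\infty$-algebra $A=h(\one)$, compatibly with base change \cite{Spi18}. By Lemma \ref{lem:arith}(1), the connective cover of $A$ is $\F_\ell[t]$. Put
\[
\bar h(Z)=h(Z)\otimes_{\F_\ell[t]}\F_\ell .
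\]
For example, $\bar h(\Sigma^{0,-a}J)$ is $\F_\ell$, placed in degree $0$ and twist $a$. A complex is \emph{coconnective} if it lies in cohomological degrees $\ge0$.

\begin{proposition}\label{prop:crit}
Let $Z\in\mathcal T$.
\begin{enumerate}
\item If $\bar h(Z)=0$, then $Z=0$.
\item Suppose that $\bar h(Z)$ is coconnective. Then every linear form on the twist $a$ part of $H^0\bar h(Z)$ is induced by a map $Z\to\Sigma^{0,-a}J$.
\item Suppose that $\ell=2$ and that $\bar h(Z)$ lies in twists $\ge2$. Then $\tau^2\colon\map(Z,\Sigma^{0,-2}J)\to\map(Z,J)$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The twists in $h(Z)$ are bounded below, so $\bar h(Z)=0$ implies $Z\wedge\HF_\ell=0$. By Lemma \ref{lem:slices}(3), the tower $\{Z\wedge f_n\one/(\ell,\delta)\}$ is then constant with value $Z/(\ell,\delta)$. On the other hand, this tower has pro-zero homotopy groups for every object of $\mathcal T$. Indeed, this condition is thick, and it holds for the generators by the projection formula and Theorem \ref{thm:conv}(2).

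(2) By Lemma \ref{lem:arith}(1), the cofiber $\bar I$ of $\F_\ell\to\bar A=\bar h(\one)$ lies in degrees $\ge1$ and in twists $\ge0$. Put
\[
N=\bar h(Z)\otimes_{\bar A}\F_\ell=\bar h(c_*c^*Z).
\]
The bar construction filters $N$ with layers $\bar h(Z)\otimes(\bar I[1])^{\otimes n}$ for $n\ge0$, and all of these are coconnective. So $N$ is coconnective, and $H^0\bar h(Z)\to H^0N$ is injective; compare \cite[\S4.1]{Lur}. Extend the given form to $H^0N$.

By adjunction, $\map(c^*Z,\Sigma^{0,-a}\HF_\ell/t)$ is the $\F_\ell$-linear dual of the twist $a$ part of $N$. Thus it is connective for every $a$, and the form defines a class in its $\pi_0$. In $\SH(K)^\cell$ we have
\[
\HF_\ell\simeq\lim_m\HF_\ell/t^m,\qquad \HZ^\wedge\simeq\lim_m\HZ/\ell^m,\qquad \one^\wedge\simeq\lim_n(\one/f_n\one)^\wedge .
\]
The first equivalence holds because motivic cohomology vanishes in negative twists, and the last holds by Theorem \ref{thm:conv}(2). In each tower, the layers are finite extensions of suspensions $\Sigma^{p,q}$ of the first term, with $p\ge0$.

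A tower of spectra with connective layers has a connective limit, which maps onto $\pi_0$ of every stage. Apply this to $\map(c^*Z,\Sigma^{0,-a}(-))$, for all $a$ and for the three towers in turn. We find that our class lifts to a map $c^*Z\to(S^{0,-a})^\wedge$. Its adjoint is the required map.

(3) Here $K=\CC$, and $\tau$ lifts $t$. The bar filtration shows that $N$ lies in twists $\ge2$. So $\map(c^*Z,\Sigma^{p,q-a}\HF_2/t)=0$ for $q\ge0$ and $a\le1$. The last two towers build $\one^\wedge/\tau$ from the spectra $\Sigma^{p,q}\HF_2/t$ with $q\ge0$. Hence $\map(c^*Z,\Sigma^{0,-a}\one^\wedge/\tau)=0$ for $a=0,1$.
\end{proof}

If $Z\in\mathcal T$ and $\bar h(Z)$ is finite and lies in degree $0$, then (1) and (2) show that $Z$ is a finite sum of Tate twists of $J$. In particular
\[
E(\CC)^\wedge\simeq\bigoplus_{0\le a<e}\Gamma_a(K,E)^\wedge ,
\]
so the invariants of $K$ are natural summands of those of $\CC$.

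\subsection{The models}

\begin{theorem}\label{thm:model}
Let $R$ be any number ring and $\ell$ any prime. Put $a_j=\dim H^0\bar C(j)$ and $b_j=\dim H^1\bar C(j)$. For $E\in\SH(R)^\cell$ there is a natural fiber sequence
\[
\cof\big(E(R)^\wedge\to E(Y)^\wedge\big)\longrightarrow
\bigoplus_{j=0}^{e+1}\big(\Gamma_j(K,E)^\wedge\big)^{a_j}\longrightarrow
\bigoplus_{j=0}^{e+1}\big(\Gamma_j(K,E)^\wedge\big)^{b_j}.
\]
\end{theorem}

\begin{proof}
Let $g\colon Y\to\Spec(R)$ be the structure map, and put $Z=\cof(\one\to g_*\one)$. Then $\bar h(Z)=\bigoplus_j\bar C(j)$. By Lemma \ref{lem:arith}(3) and Proposition \ref{prop:crit}(2), there is a map
\[
Z\to\bigoplus_j(\Sigma^{0,-j}J)^{a_j}
\]
which is bijective on $H^0\bar h$. Let $Z'$ be its cofiber. Then $\bar h(Z')$ is $H^1\bar h(Z)$, placed in degree $0$. Hence $Z'\simeq\bigoplus_j(\Sigma^{0,-j}J)^{b_j}$. Smash the resulting fiber sequence with $E$, complete, and take sections.
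\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $R=\Z$ and $\ell=2$. Then $C(0)=C(1)=0$, because $\Z^\times=\{\pm1\}$ and $\mathrm{Pic}(\Z)=0$. The group $H^1_\et(\Z[1/2],\F_2)$ has as basis the Kummer classes of $-1$ and $2$. In all other degrees restriction to $\RR$ is bijective. So for $j\ge2$ the complex $C(j)$ is $\F_2$ in degree $0$, generated by the class of $2$. Thus $\bar h(Z)$ is $\F_2$ in degree $0$ and twist $2$, where $Z=\cof(\one\to g_*\one)$.

The automorphism $\psi$ acts on $J$ as an object under $\one$. The composite $g_*\one\to J\xrightarrow{\psi-1}J$ therefore induces a map $\varphi\colon Z\to J$. By Proposition \ref{prop:crit}(3), we have $\varphi=\tau^2\theta$ for a unique $\theta\colon Z\to\Sigma^{0,-2}J$.

In degree $0$ and twist $2$, the map $h(\varphi)$ is the composite
\[
H^0C(2)\subset H^1_\et(\Z[1/2],\F_2)\longrightarrow\F_2
\]
which evaluates a Galois character at $\psi$. It is nonzero because $\psi(\sqrt2)=-\sqrt2$. So $\bar h(\theta)$ is an equivalence, and $\theta$ is an equivalence by Proposition \ref{prop:crit}(1). Now smash with $E$ as before.
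\end{proof}

\section{Applications to the motivic stable stems}\label{sec:app}

\subsection{Finite generation}

\begin{theorem}\label{thm:fg}
For every number ring $R$, the groups $\pi_{s,w}(\one_R)$ are finitely generated.
\end{theorem}

\begin{proof}
The proof of Theorem \ref{thm:conv}(2) shows that $\{\pi_{s,w}(f_n\one/\rho)\}$ is pro-zero. So $\pi_{s,w}(\one/\rho)$ injects into $\pi_{s,w}((\one/f_n\one)/\rho)$ for $n\gg0$. The motivic cohomology groups of $R$ are finitely generated \cite{Kah}. By Lemma \ref{lem:slices}(3), so is $\pi_{s,w}(\one/\rho)$.

For $s\ll0$ we have $\pi_{s,w}(\HF_\ell/\rho)=0$ for all $w$ and all $\ell$. For $\ell=2$ this is Lemma \ref{lem:bounds}(2), and for odd $\ell$ the motivic cohomology of $R$ lies in degrees $\le2$. By finite generation $\pi_{s,w}(\HZ/\rho)=0$ for $s\ll0$. The injection above then gives $\pi_{s,w}(\one/\rho)=0$ for $s\ll0$.

Thus $\rho\colon\pi_{s,w}\one\to\pi_{s-1,w-1}\one$ always has finitely generated kernel, and it is bijective for $s\ll0$. The colimit along $\rho$ is $\pi_{s,w}\one[\rho^{-1}]=(\pi_{s-w})^{r_1}$, which is finitely generated. The theorem follows by induction on $s$, with $s-w$ fixed.
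\end{proof}

\subsection{Relation to \'etale cohomotopy}
By \cite{Bac21}, \'etale localization gives a symmetric monoidal, colimit preserving functor $\Real$ from $\SH(R)$ to $\ell$-complete \'etale hypersheaves of spectra on $R[1/\ell]$. The stalks of $\Sph(n)=\Real(S^{0,n})$ are $\ell$-complete spheres of dimension $0$. We have $\Real(\Sigma^{0,j}\HZ)=\Z_\ell(j)$, and the induced map on sections is the usual comparison map \cite{BEO}. By Lemma \ref{lem:slices}(2), the sheaf $\Real(f_m\one)/\ell$ is $m$-connective. Write $E_\et(X)$ for the sections of $\Real(E)$ over $X[1/\ell]$.

\begin{proposition}\label{prop:etale}
Let $E=\Sigma^{0,n}f_m\one$ with $m+n\ge2$, for example $E=S^{0,n}$ with $n\ge2$. Outside the real case, $E(R)^\wedge\to E_\et(R)$ is an equivalence. In the real case,
\[
E(R)^\wedge\simeq E_\et(R)\times_{E_\et(Y)}E(Y)^\wedge .
\]
\end{proposition}

\begin{proof}
The corresponding statements for $E/f_kE$ follow from Lemmas \ref{lem:slices}(3) and \ref{lem:arith}(2). It remains to check that the tower $\{f_kE/(\ell,\delta)\}_k$ contributes pro-zero homotopy groups. For the motivic terms this is Theorem \ref{thm:conv}(2). The connectivity of $\Real(f_kE)/\ell$ tends to infinity. Outside the real case, $R[1/\ell]$ has finite $\ell$-cohomological dimension. In the real case the same is true of its cohomology relative to $Y$ \cite[II.3]{Mil}. This handles the \'etale terms.
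\end{proof}

\begin{lemma}\label{lem:constant}
For odd $\ell$, the sheaf $\Real(f_m\one)$ is the completed constant sheaf on $\Sph_m$.
\end{lemma}

\begin{proof}
We may take $R=\Z$. Put $\mathcal F=\Real(f_m\one)$, and let $\mathcal F_\CC$ be its stalk at $\CC$. Over $\CC$, motivic and \'etale cohomology mod $\ell$ agree in all twists $\ge0$. The argument of Proposition \ref{prop:etale} therefore gives
\[
\mathcal F_\CC\simeq\Gamma_m(\CC,f_m\one)^\wedge\simeq\Gamma_m(\CC)^\wedge\simeq(\Sph_m)^\wedge_\ell .
\]

Let $\gamma$ be an automorphism of $\CC$ whose cyclotomic character topologically generates $\Z_\ell^\times$. We claim that $\gamma$ acts on $\mathcal F_\CC$ by a map homotopic to the identity. Let $M=\Real(\MGL)_\CC$. For $k\ge m$, the fiber of $f_m\one\to\mathrm{Tot}_{k-1}f_m(\MGL^{\wedge\bullet+1})$ is $I^k$, whose realization is $k$-connective. The description of $f_m\MGL$ in the proof of Lemma \ref{lem:slices} shows that $f_m(\MGL^{\wedge i})$ realizes to $\tau_{\ge2m}M^{\wedge i}$. Hence
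\[
\mathcal F_\CC\simeq\mathrm{Tot}\,\big(\tau_{\ge2m}M^{\wedge\bullet+1}\big),
\]
with completed smash products. Here $\gamma$ acts through an automorphism of the $E_\infty$-ring $M$. Any two ring maps $M\to M$ induce cosimplicially homotopic endomorphisms of the \v Cech conerve $M^{\wedge\bullet+1}$. Such homotopies are preserved by every functor applied levelwise, and by totalization. This proves the claim.

Next, the map
\begin{equation}\label{eq:circle}
\Gamma_\et(\Z[1/\ell],\mathcal G)\longrightarrow\fib(\gamma-1\colon\mathcal G_\CC\to\mathcal G_\CC)
\end{equation}
is an equivalence for $\mathcal G=\F_\ell$. Indeed, $H^1$ is $\mathrm{Hom}(\Z_\ell^\times,\F_\ell)$ by the Kronecker--Weber theorem, and then $H^2=0$ by Tate's Euler characteristic formula. By Lemma \ref{lem:slices}(2)--(4), the sheaf $\mathcal F/\ell$ is a finite extension of shifts of the constant sheaf $\F_\ell$, up to an arbitrarily connective error. So \eqref{eq:circle} is an equivalence for $\mathcal G=\mathcal F$, and the homotopy sheaves of $\mathcal F/\ell$ are locally constant.

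By the claim, the identity of $\mathcal F_\CC$ lifts to a map $\mathcal F_\CC\to\Gamma_\et(\Z[1/\ell],\mathcal F)$. The adjoint map from the constant sheaf to $\mathcal F$ is an equivalence on the stalk at $\CC$. Modulo $\ell$ both sheaves have locally constant homotopy sheaves, so it is an equivalence.
\end{proof}

For odd $\ell$ and any number ring $R$, Proposition \ref{prop:etale} and Lemma \ref{lem:constant} give a fiber sequence
\begin{equation}\label{eq:main}
\big(\Gamma_\et(R[1/\ell],\Sph(-w))\wedge\Sph_{w+2}\big)^\wedge_\ell\longrightarrow\Gamma_w(R)^\wedge\longrightarrow\Gamma_w(R,\one/f_{w+2}\one)^\wedge .
\end{equation}
We moved $\Sph_{w+2}$ outside the sections using finite cohomological dimension. The last term involves only the two slices $s_w\one$ and $s_{w+1}\one$, and the motivic cohomology of $R$ in twists $0$ and $1$.

\subsection{The integers}

\begin{proof}[Proof of Theorem \ref{thm:stems}]
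Finite generation is Theorem \ref{thm:fg}, and (1) is Theorem \ref{thm:two} for $E=S^{0,-w}$. Let $\ell$ be odd, so that $e=\ell-1$. The real spectrum of $\Z$ is a point, so the minus part of $\Gamma_w(\Z)^\wedge_\ell$ is $(S^w)^\wedge_\ell$. It remains to determine $\Gamma_w(\Z)^\wedge$.

By Lemma \ref{lem:slices}(4) and Theorem \ref{thm:conv}(2), over $\Z$, $\F_q$, $K$ and $\CC$ the spectrum $\Gamma_w(-)/(\ell,\delta)$ is the limit of a tower built from shifts of the complexes $\F_\ell(j)$ with $j\equiv-w$ modulo $e$. In particular $\Gamma_w(K)^\wedge$ is $(\Sph_w)^\wedge_\ell$ if $e\mid w$, and it is zero otherwise.

(2) Suppose that $e\mid w$. For $j>0$ divisible by $e$, Lemma \ref{lem:arith}(2) gives $\F_\ell(j)(\Z)\simeq R\Gamma_\et(\Z[1/\ell],\F_\ell)$. We computed this complex after \eqref{eq:circle}. By the choice of $q$, it maps by an equivalence to $\F_\ell(j)(\F_q)$. The same is clear for $j\le0$. Hence $\Gamma_w(\Z)^\wedge\simeq\Gamma_w(\F_q)^\wedge_\ell$.

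The same computation shows that $a_e=1$, and that all other $a_j$ and $b_j$ with $e\mid j$ vanish. For $E=S^{0,-w}$, Theorem \ref{thm:model} therefore reduces to a fiber sequence
\begin{equation}\label{eq:odd}
\Gamma_w(\Z)^\wedge\to(\Sph_w)^\wedge_\ell\to(\Sph_{w+e})^\wedge_\ell .
\end{equation}

(3) Suppose that $e\nmid w$. The last term of \eqref{eq:main} vanishes, because the twist $0$ does not occur and $\F_\ell(1)(\Z)=0$. The spectrum $P=\Gamma_\et(\Z[1/\ell],\Sph(-w))$ is $\ell$-complete and bounded below, and its $\ell$-adic homology is $R\Gamma_\et(\Z[1/\ell],\Z_\ell(-w))$. Since $e\nmid w$, the mod $\ell$ homology of $P$ is finite and lies in degrees $-1$ and $-2$. So $P$ is the cofiber of a map between finite sums of copies of $(S^{-2})^\wedge_\ell$. This map is a matrix over $\Z_\ell$. Its Smith normal form gives $P\simeq(\Sigma^{-1}M(H^1)\oplus\Sigma^{-2}M(H^2))^\wedge_\ell$.
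\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zero}]
By finite generation it suffices to compute the completions. The spectrum $\Sph_w$ is $w$-connective. The quotients $\Sph_0/\Sph_1$ and $\Sph_1/\Sph_2$ are the Eilenberg--Mac Lane spectra of $\Z$ in degree $0$ and of $\F_2$ in degree $1$. Hence $\Sph_1=\tau_{\ge1}S^0$ and $\Sph_2=\tau_{\ge2}S^0$.

For odd $\ell$ we have $(\Sph_{\ell-1})^\wedge_\ell\simeq(\Sph_1)^\wedge_\ell$. The sequence \eqref{eq:odd} for $w=0$ is split by the unit $S^0\to\Gamma_0(\Z)$. Together with the minus part, this gives the $\ell$-primary part of $\pi_s\oplus\pi_s\oplus\pi_{s+1}$.

For $\ell=2$, Theorem \ref{thm:stems}(1) gives a fiber sequence
\[
\Gamma_0(\Z)^\wedge_2\to\Gamma_0(\RR)^\wedge_2\to(\tau_{\ge2}S^0)^\wedge_2 .
\]
We show that the first map is split surjective on $\pi_s$ for $s\ge1$. The Galois extension $\Z[1/2,\sqrt{-1}]$ of $\Z[1/2]$ defines a map from the $C_2$-equivariant stable stem $\pi_s^{C_2}$ to $\pi_{s,0}(\one_{\Z[1/2]})$ \cite[\S10]{BHo}. Its composite with restriction to $\RR$ is an isomorphism \cite{HO}.

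Next we compare $\Z$ with $\Z[1/2]$ using the slice tower, which converges for both by Theorem \ref{thm:conv}(2). The cofiber of $\F_2(j)(\Z)\to\F_2(j)(\Z[1/2])$ is zero for $j\ne1$ and is $\F_2[-1]$ for $j=1$. Since $s_1\one=\Sigma^{1,1}\HF_2$, the cofiber of $\Gamma_0(\Z)^\wedge_2\to\Gamma_0(\Z[1/2])^\wedge_2$ is $\F_2$ in degree $0$. So this map is bijective on $\pi_s$ for $s\ge1$, and we obtain the splitting.

For $s\ge1$ the long exact sequence now gives $\pi_{s,0}(\one_\Z)^\wedge_2\cong(\pi_s^{C_2}\oplus\pi_{s+1})^\wedge_2$. Finally, the tom Dieck splitting gives $\pi_s^{C_2}\cong\pi_s\oplus\pi_s\oplus\pi_s(\Sigma^\infty\RR\mathrm P^\infty)$.
\end{proof}

\end{document}
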